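\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,a4wide}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pol}{pole}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\Aff}{\mathbb{A}^1}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ps}[2]{#1[\![#2]\!]}
\newcommand{\ls}[2]{#1(\!(#2)\!)}
\title{Liftable Galois Covers with Prescribed Inertia}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $Y\to X$ be a Galois cover of curves over an algebraically closed field of characteristic $p$. We determine when it can be deformed into a cover which lifts to characteristic $0$, without changing the base curve, the Galois group, the branch points or the inertia. The condition is group-theoretic, and it always holds if the inertia groups are $p$-groups. We deduce that Abhyankar's conjecture for the affine line holds with good reduction: every quasi-$p$ group is the group of an \'etale cover of $\Aff$ whose compactification lifts. On every other affine curve the analogous statement fails, but holds with one extra branch point. We also show that every Galois cover lifts after a base change which preserves its Galois group and its wild inertia groups.
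\end{abstract}

\subsection*{Introduction}
Let $k$ be an algebraically closed field of characteristic $p$, and let $Y\to X$ be a $G$-Galois cover of connected smooth projective $k$-curves. The cover \emph{lifts} if $Y$, with its $G$-action, is the special fibre of a smooth projective curve with $G$-action over a complete discrete valuation ring $R$ of characteristic $0$. A \emph{local action} is a faithful action of a finite group on $\ps{k}{z}$, and it lifts if it is the reduction of an action on some $\ps{R}{Z}$. By the \emph{local-global principle}, a cover lifts if and only if the local actions of all its inertia groups lift; see Green--Matignon \cite{GM}, Bertin--M\'ezard \cite{BM} or Obus \cite{Survey}.

All local actions of cyclic groups lift. This is the Oort conjecture, proved by Obus--Wewers \cite{OW} and Pop \cite{Pop}. For $p=2$ the same holds for $A_4$ (Obus \cite{A4}) and for the dihedral group $D_4$ of order $8$ (Weaver \cite{Weaver}). For odd $p$, dihedral and metacyclic groups are treated in recent work of Hayashi \cite{Hayashi} and Kalita--Ray \cite{KR}. Outside a short list, however, every inertia group has actions which do not lift (Chinburg--Guralnick--Harbater \cite{CGH}).

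For general groups much less is known. Matignon \cite{Matignon} constructed liftable actions of all elementary abelian $p$-groups, and asked in \cite{Problems} whether every $p$-group has one. Brewis \cite{Brewis} found the first examples for a nonabelian $p$-group, namely $D_4$. The main result which applies to every cover is that of Garuti \cite{Garuti}: a lift exists if $Y$ is replaced by a birational curve with cusps.

In this paper we keep the curves smooth, and ask how much of the Galois theory of curves in characteristic $p$ comes from characteristic $0$. For instance, Raynaud \cite{Raynaud} proved Abhyankar's conjecture that every \emph{quasi-$p$} group, i.e.\ every finite group generated by its $p$-subgroups, is the group of an \'etale cover of $\Aff_k$. Harbater \cite{Harbater94} treated all affine curves. Can these covers be chosen liftable? We answer this question. More generally, we show that a single group-theoretic condition decides whether a given cover can be deformed into a liftable one with the same branch points and inertia. Our results do not decide whether the given cover itself lifts, and they give no information on the ring $R$.

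\subsection*{Overview}
The \emph{type} of a $G$-cover records, for each branch point, the conjugacy class of the pair $(I_y,\chi_y)$. Here $I_y$ is the inertia group of a point $y$ above the branch point, and $\chi_y$ is its character on the tangent line at $y$. In Section \ref{sec:galois} we introduce \emph{admissible} pairs (Definition \ref{def:adm}). A pair is always admissible if $I_y$ is cyclic or a $p$-group. We then define a family of local actions, the \emph{separated} ones. Section \ref{sec:families} contains the facts on specialization and patching that we need.

In Section \ref{sec:lifting} we show that sufficiently separated actions of admissible groups lift. We do so by splitting the branch point in characteristic $p$, with constant genus, until all inertia groups are cyclic. The definition of a separated action leaves its lower order terms free. For this reason \emph{every} action of an admissible group is a degeneration of separated ones, which leads to our main result.

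\textbf{\ref{thm:main} Theorem.} {\sl A $G$-cover of $X$ can be deformed into a liftable $G$-cover of $X$ of the same type if and only if all pairs $(I_y,\chi_y)$ are admissible. The conductors need only grow by a factor depending on the inertia groups.}

This is proved in Section \ref{sec:proof}, together with the following two theorems.

\textbf{\ref{thm:abh} Theorem.} {\sl Every quasi-$p$ group is the group of a liftable cover of $\PP_k$ which is \'etale over $\Aff_k$. On any other affine curve, Abhyankar's conjecture fails for liftable covers, but holds if one extra branch point is allowed.}

\textbf{\ref{thm:base} Theorem.} {\sl Every Galois cover lifts after a separable base change which preserves its Galois group and its wild inertia groups.}

Several ideas are borrowed. Pop \cite{Pop} introduced equicharacteristic deformations into the local lifting problem; see also \cite{A4,Weaver}. The product formula of Lemma \ref{lem:moore} comes from the study of logarithmic differential forms by Matignon \cite{Matignon}, Pagot \cite{Pagot}, Fresnel--Matignon \cite{FM} and Matignon--Pagot--Turchetti \cite{MPT}. Central extensions with large conductors satisfying congruences were used in \cite{CGH} to make Bertin's obstruction vanish. The use of patching to alter wild ramification is due to Harbater \cite{Harbater93,Harbater03}. Lemma \ref{lem:embed} is a local form of the fixed point argument of Duncan--Reichstein \cite{DR} and Reichstein--Vistoli \cite{RV}.

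\subsection*{Notations}
Groups act on schemes from the left. Covers are connected, whereas torsors need not be. We write $K=\ls{k}{t}$, and $\Omega$ denotes an algebraic closure of $\ls{k}{\varpi}$. For a power $q$ of $p$, the subfield of $q$-th powers of a field $F$ is $F^q$.

For $f\in K$ we put $\pol(f)=\max(0,-\ord f)$. If $M$ is a finite $\Fp$-vector space, then $\lambda$ always denotes a nonzero linear form $M\to\Fp$. For $f\in M\otimes_{\Fp}K$ we have $\lambda f\in K$, and we put $\pol(f)=\max_\lambda\pol(\lambda f)$. The \emph{conductor} of a Galois extension of local fields is its largest upper ramification jump, or $0$ if the extension is trivial.

Constants implied by $O(\cdot)$ depend only on the inertia group under consideration. In particular they do not depend on $k$, on the action, or on the parameter $q$ used below.

\section{Some Galois theory}\label{sec:galois}

\subsection{Admissible inertia groups}
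A group with a local action has the form $I=P\rtimes C$, where $P$ is a $p$-group and $C$ is cyclic of order $m$ prime to $p$. The tangent character $\chi:I\to k^*$ has kernel $P$. We write $\Fp(\chi)$ for the subfield of $k$ generated by the values of $\chi$, with $C$ acting through $\chi$. This is an irreducible $\Fp[C]$-module, and $\Fp(\chi^p)\simeq\Fp(\chi)$.

\begin{defn}\label{def:adm}
The pair $(I,\chi)$ is \emph{admissible} if either $C=1$, or both of the following hold.
\begin{enumerate}
\item The centralizer $P^C$ of $C$ in $P$ is cyclic.
\item Each composition factor of $P$, as a group with operators $C$, is either the trivial module $\Fp$ or isomorphic to $\Fp(\chi)$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:nec}
If a local action of $I$ with tangent character $\chi$ lifts, then $(I,\chi)$ is admissible.
\end{prop}
\begin{proof}
Assume $C\neq1$, take a lift to $\ps{R}{Z}$, and let $\fm$ be the maximal ideal of $R$. By averaging, we may assume that $Z\circ\gamma=\tilde\chi(\gamma)Z$ for $\gamma\in C$, where $\tilde\chi$ lifts $\chi$. The point $o:Z=0$ is then the only fixed point of $C$, so $P^C$ fixes it. In characteristic $0$ the stabilizer of $o$ is cyclic. Hence it equals $P^C\times C$, and $P^C$ is cyclic.

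For $\sigma\in P$ put $a_\sigma=Z(\sigma o)\in\fm$. The linear coefficient of $Z\circ\sigma$ is $1$ modulo $\fm$. Thus $a_{\sigma\tau}\equiv a_\sigma+a_\tau$ modulo $\fm^{\nu+1}$ whenever $a_\tau\in\fm^\nu$. Moreover $a_{\gamma\sigma\gamma^{-1}}=\tilde\chi(\gamma)a_\sigma$. The sets $\{\sigma:a_\sigma\in\fm^\nu\}$ therefore form a subnormal series of $C$-stable subgroups from $P$ down to $P^C$. Each factor embeds in $\fm^\nu/\fm^{\nu+1}$, with $C$ acting through $\chi$, and this module is a direct sum of copies of $\Fp(\chi)$.
\end{proof}

\subsection{Torsors and their coordinates}
Fix $I=P\rtimes C$ and $\chi$, and put $\psi=\chi^{|P|}$. We let $C$ act on $\Spec K$ and on the $t$-line by $t\circ\gamma=\psi(\gamma)t$. Since $\Fp(\psi)\simeq\Fp(\chi)$, admissibility can be tested with $\psi$.

If $C$ acts on a scheme $S$, then a \emph{torsor} on $S$ will mean a scheme with an $I$-action and an equivariant map to $S$ which is an \'etale $P$-torsor. We use the same convention for $C$-stable subquotients of $P$. Local actions with tangent character $\chi$ correspond to connected torsors over $K$. For a torsor $\rho$ over $K$, we write $u(\rho)$ for the conductor of the extension of $K$ that it defines.

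A \emph{chain} is a series $P=P_0\supsetneq P_1\supsetneq\dots\supsetneq P_n=1$ of normal subgroups of $I$ such that each factor $M_i=P_{i-1}/P_i$ is elementary abelian and central in $P/P_i$. A chief series of $I$ gives a chain whose factors are irreducible $\Fp[C]$-modules. We write $\rho_i$ for the $P/P_i$-torsor induced by $\rho$.

We view $f\in M_i\otimes\cO(S)$ as a map $S\to M_i\otimes\mathbb{G}_a$. If this map is $C$-equivariant, then the Artin--Schreier equation $y^p-y=f$, read coordinatewise, defines an $M_i$-torsor $[f]$. Since $M_i$ is central, a $P/P_i$-torsor $\tau$ has a twist $\tau\cdot[f]$.

Let $S$ be an affine $\Fp$-scheme. As $m$ is prime to $p$, we have $H^j([S/C],M_i)=H^j(S,M_i)^C$, which vanishes for $j=2$. Hence every $P/P_{i-1}$-torsor on $S$ extends to a $P/P_i$-torsor, and any two extensions differ by a twist. Over $K$ we shall use two standard facts.
\begin{itemize}
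\item[(F1)] We have $u(\tau\cdot[f])\le\max(u(\tau),\pol f)$. Conversely, if $\tau'$ is a twist of $\tau$, then $\tau'\simeq\tau\cdot[f]$ for an equivariant $f\in M_i\otimes k[t^{-1}]$ with $\pol f\le\max(u(\tau),u(\tau'))$. Indeed, take the unique representative whose exponents are negative and prime to $p$.
\item[(F2)] Let $\xi$ be an irreducible complex representation of $P/P_i$ on which $M_i$ acts through $\lambda$. Suppose that $\pol(\lambda f)=N-1$ is prime to $p$ and exceeds $u(\tau)$. Then the Galois representation $\xi(\tau\cdot[f])$ has all slopes equal to $N-1$. It has no invariants, and its Artin conductor is $N\dim\xi$.
\end{itemize}

We now fix generic torsors for each chain, in the manner of Saltman \cite{Saltman}. Let $A_i=\prod_{j\le i}M_j\otimes\mathbb{G}_a$ over $\Fp$, with projections $x_j$. Let $T_1'$ be the trivial torsor on the point $A_0$. Inductively, put $T_i=T_i'\cdot[x_i]$ on $A_i$, and choose a $P/P_{i+1}$-torsor $T_{i+1}'$ on $A_i$ which extends $T_i$. We write $T_i(f_1,\dots,f_i)$ and $T_i'(f_1,\dots,f_{i-1})$ for the pullbacks.

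\begin{lemma}\label{lem:coord}
{\rm(a)} For all $f_j\in M_j\otimes K$ we have $u(T_i'(f_1,\dots,f_{i-1}))=O(\max_{j<i}\pol f_j)$. Here $C$ plays no role.

{\rm(b)} Every torsor $\rho$ over $K$ is isomorphic to some $T_n(f_1,\dots,f_n)$, where the $f_i\in M_i\otimes k[t^{-1}]$ are equivariant and $\pol f_i=O(u(\rho))$.
\end{lemma}
\begin{proof}
The torsor $T_i'$ is a tower of $\mathbb{Z}/p$-torsors over affine schemes. It is therefore given by equations $y_s^p-y_s=h_s(x,y_1,\dots,y_{s-1})$ with fixed polynomials $h_s$. Let $\delta=\max\pol f_j$. If $\delta=0$, the pullback is trivial. Otherwise, by induction on $s$, the specializations of $h_s$ and $y_s$ have poles of order $O(\delta)$. The resulting extension of $K$ is thus a tower of Artin--Schreier extensions with jumps $O(\delta)$. Its different exponent is $O(\delta)$, and this bounds its conductor. This proves (a). Part (b) follows from (a) and (F1) by induction on $i$.
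\end{proof}

\subsection{Separated torsors}
\begin{defn}\label{def:sep}
Let $q\ge4$ be a power of $p$. A torsor $\rho$ over $K$ is \emph{$q$-separated} for a given chain if, for each $i$, we can write
\[
\rho_i\simeq\tau_i\cdot[r_i+g_it],\qquad r_i\in M_i\otimes K,\quad g_i\in M_i\otimes K^q,
\]
where $\tau_i$ is a $P/P_i$-torsor, $r_i$ and $g_it$ are equivariant, and for all $\lambda$
\[
\pol(\lambda g_i)>0,\qquad \pol(\lambda g_i)\ge q\cdot\max\bigl(u(\tau_i),\pol(\lambda r_i)\bigr).
\]
We then let $N_i$ and $N_i^+$ be the minimum and the maximum of $\pol(\lambda g_i)$ over $\lambda$.
\end{defn}

A $q$-separated torsor is $q'$-separated for every power $q'$ of $p$ with $4\le q'\le q$. By (F2), no nontrivial irreducible representation of $P$ has Galois invariants, so $\rho$ is connected. Also $N_{i-1}^+-1\le u(\rho_{i-1})\le u(\tau_i)\le N_i/q$, and hence
\begin{equation}\label{eq:growth}
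N_{i-1}^+\le 2N_i/q.
\end{equation}

\begin{lemma}\label{lem:normal}
There is a power $c=O(1)$ of $p$ such that the following holds for every $cq$-separated torsor $\rho$.

{\rm(a)} The torsor $\rho$ is $q$-separated with $\tau_i=T_i'(f_1,\dots,f_{i-1})$, where $f_j$ is the polar part of $r_j+g_jt$.

{\rm(b)} If deleting $P_a$ from the chain leaves a chain, then $\rho$ is $q$-separated for the shorter chain.
\end{lemma}
\begin{proof}
(a) We use induction on $i$. Both $\tau_i$ and $T_i'(f_1,\dots,f_{i-1})$ extend $\rho_{i-1}$. Their conductors are $O(N_i/cq)$, by Lemma \ref{lem:coord} and (\ref{eq:growth}). By (F1), their difference can be absorbed into $r_i$.

(b) Identify $M_a$ with a $C$-stable complement to $M_{a+1}$ in $P_{a-1}/P_{a+1}$. By Lemma \ref{lem:coord}, $\tau_a$ extends to a $P/P_{a+1}$-torsor $\tau$ with $u(\tau)=O(N_a/cq)$. Both $\tau\cdot[r_a+g_at]$ and $\tau_{a+1}$ extend $\rho_a$. By (F1) and (\ref{eq:growth}), they differ by some $r'\in M_{a+1}\otimes K$ with $\pol r'=O(N_{a+1}/cq)$. Thus
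\[
\rho_{a+1}\simeq\tau\cdot[(r_a+r'+r_{a+1})+(g_a+g_{a+1})t].
\]
A form $\lambda$ which vanishes on $M_{a+1}$ sees only $r_a$ and $g_a$. For any other $\lambda$ we have $\pol\lambda(g_a+g_{a+1})=\pol(\lambda g_{a+1})\ge N_{a+1}$. In both cases the required inequalities hold once $c$ is large enough.
\end{proof}

\subsection{Moore determinants}
The next lemma will allow us to deform $g_i$ in such a way that none of the functions $\lambda g_i$ acquires a zero.

\begin{lemma}\label{lem:moore}
Let $E$ be an $\Fp$-vector space of dimension $d\ge1$, and let $F$ be a field of characteristic $p$.

{\rm(a)} For each injective linear map $Q:E\to F$ there is a unique $g\in E\otimes F$ such that
\begin{equation}\label{eq:moore}
\lambda g=\prod_{e\in E,\ \lambda(e)=1}Q(e)^{-1}\qquad\text{for all }\lambda.
\end{equation}

{\rm(b)} Let $q=p^{d-1}q_1$ with $q_1$ a power of $p$, and let $g\in E\otimes F^q$ satisfy $\lambda g\ne0$ for all $\lambda$. Then $g$ arises from a unique $Q$, and $Q$ takes its values in $F^{q_1}$.
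\end{lemma}
\begin{proof}
Choose a basis $e_1,\dots,e_d$, write $g=\sum e_s\otimes g_s$, and consider the equations
\begin{equation}\label{eq:system}
\sum_sg_sQ(e_s)^{p^j}=0\quad(0\le j<d-1),\qquad\sum_sg_sQ(e_s)^{p^{d-1}}=1.
\end{equation}
Recall that the Moore determinant $\det(x_s^{p^j})$ of $\Fp$-independent elements $x_s$ is nonzero. So an injective $Q$ determines a solution $g$ of (\ref{eq:system}). The polynomial $\Psi(x)=\prod_{\lambda(e)=0}(x+Q(e))$ is additive and monic of degree $p^{d-1}$. Hence $\sum g_s\Psi(Q(e_s))=1$. Since $\Psi(Q(e_s))=\lambda(e_s)\prod_{\lambda(e)=1}Q(e)$, this is (\ref{eq:moore}).

For (b), take the $p^j$-th root of the $j$-th equation in (\ref{eq:system}). This gives a linear system for the $Q(e_s)$ over $F^{q_1}$. Up to sign, its determinant is the Moore determinant of the $g_s^{1/p^{d-1}}$, so it has a unique solution. If $Q$ were not injective, some monic additive polynomial of degree $p^{d-1}$ would vanish on $Q(E)$, contradicting (\ref{eq:system}).
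\end{proof}

\section{Specialization and patching}\label{sec:families}
The three lemmas of this section are of a standard nature. We include proofs in the forms that we need.

\begin{lemma}\label{lem:closed}
{\rm(a)} Let $\cY\to S$ be a smooth projective family of connected curves with a fibrewise faithful $G$-action, over an integral $\Fp$-scheme. If a geometric fibre over the generic point lifts, then every geometric fibre lifts.

{\rm(b)} If $X_\Omega$ has a liftable $G$-cover whose branch points lie in $X(k)$, then $X$ has a liftable $G$-cover of the same type and with the same conductors.
\end{lemma}
\begin{proof}
Smooth proper curves with a $G$-action form an algebraic stack $\mathcal M$, locally of finite type over $\mathbb{Z}_p$. Let $\mathcal M'$ be the closed substack defined by the ideal of $p$-power torsion. A liftable curve over an algebraically closed field $\kappa$ is a point of $\mathcal M'$. Conversely, a smooth chart of $\mathcal M'\otimes W(\kappa)$ is flat and locally of finite type over $W(\kappa)$, so each of its $\kappa$-points extends to a point over a finite extension of $W(\kappa)$. Thus liftability is a closed condition, which proves (a).

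For (b), spread the cover out over a finitely generated $k$-subalgebra of $\Omega$. After localizing, we obtain a smooth family whose ramification points are disjoint sections with constant ramification groups and tangent characters. Now apply (a) to a closed fibre.
\end{proof}

\begin{lemma}\label{lem:genus}
Let $\mathcal U\subset\PP_{\ps{k}{\varpi}}$ be the complement of a $C$-stable divisor which is flat over $\ps{k}{\varpi}$. Let $\tilde\rho$ be a torsor on $\mathcal U$ with connected special fibre. Let $Y_0$ and $Y_\Omega$ be the smooth compactifications of its special and geometric generic fibres, and assume that they have the same Euler characteristic. Then $Y_\Omega$ is connected. If the $I$-curve $Y_\Omega$ lifts, then so does $Y_0$.
\end{lemma}
\begin{proof}
Choose a finite extension $A$ of $\ps{k}{\varpi}$ over whose fraction field the smooth curve $Y_\Omega$ is defined. Let $\cY$ be the normalization of $\PP_A$ in $\tilde\rho$. Its special fibre has no embedded points and is generically \'etale over $\PP_k$. It is therefore reduced, with normalization $Y_0$. By flatness and the assumption, the structure sheaves of $\cY_k$ and $Y_0$ have the same Euler characteristic, so $\cY_k=Y_0$. Hence $\cY$ is smooth with geometrically connected fibres, and Lemma \ref{lem:closed} applies.
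\end{proof}

\begin{lemma}\label{lem:patch}
Let $B\subset X$ be finite and nonempty, and let $T$ be a $G$-torsor on $U=X\setminus B$. For each $b\in B$, write $\hat\cO_{X,b}=\ps{k}{s}$, and let $T_b$ be a $G$-torsor over $\ps{k}{s,\varpi}[1/s]$ whose fibre at $\varpi=0$ is the restriction of $T$. Then there is a $G$-torsor on $U\times\Spec\ps{k}{\varpi}$ which has special fibre $T$ and induces all the $T_b$.

Suppose that, for some $b$, the stabilizer of a connected component of $T_b$ acts transitively on the connected components of $T$. Then the geometric generic fibre of this torsor is connected.
\end{lemma}
\begin{proof}
Let $S_b$ be the normalization of $\ps{k}{s,\varpi}$ in $T_b$. It is finite and Cohen--Macaulay, hence free over $\ps{k}{s,\varpi}$. Modulo $\varpi^j$, the \'etale torsor $T_b$ is canonically isomorphic to the constant deformation of its special fibre. We can therefore glue the algebras $S_b/\varpi^j$ to the constant deformation of $T$. This gives compatible finite flat algebras with $G$-action on $X\times\Spec k[\varpi]/\varpi^j$. By Grothendieck's existence theorem, they come from a finite flat map $\cY\to X\times\Spec\ps{k}{\varpi}$.

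Every point of $\cY$ specializes to a closed point of the special fibre. The completed local rings at these points are regular or are factors of some $S_b$. It follows that $\cY$ is normal, and that it is an \'etale $G$-torsor over $U\times\Spec\ps{k}{\varpi}$.

The special fibre $\cY_k$ is reduced, being flat and generically \'etale over $X$. Under the last hypothesis, some point above $b$ lies on all its irreducible components. Then $H^0(\cY_k,\cO)=k$, so the generic fibre is geometrically connected by semicontinuity. Being normal, it is geometrically irreducible.
\end{proof}

\section{Lifting separated actions}\label{sec:lifting}
We regard $\psi$ as a character with values in $\overline{\mathbb{F}}_p$. Call a chain \emph{good} if there is a $q$ such that, for every algebraically closed field $k\supset\overline{\mathbb{F}}_p$, every $q$-separated torsor over $\ls{k}{t}$ defines a liftable local action. The goal of this section is the following theorem.

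\begin{thm}\label{thm:sep}
If $C=1$, then every chain is good. If $C\ne1$ and $(I,\chi)$ is admissible, then every chain with irreducible factors is good.
\end{thm}

The proof is an induction, and the next proposition is its main step.

\begin{prop}\label{prop:split}
Consider a chain, an index $h$, and a $C$-stable decomposition $M_h=V\oplus W$ with $\dim V\le1$ and $W\ne0$. Assume that $V\neq0$ if $C=1$, and that $W\simeq\Fp(\psi)$ if $C\ne1$. Then the chain is good provided that the following chains are good (a zero factor is to be omitted).
\begin{enumerate}
\item All chains of all $p$-groups of order less than $|I|$, taken with trivial tame part.
\item If $h=1$: the chain of $P'\rtimes C$ with factors $V,M_2,\dots,M_n$, where $P'$ is the preimage of $V$ in $P$.
\item If $h>1$: the chain of $I$ with factors $M_1,\dots,M_{h-1},\,M_h/V,\,V,\,M_{h+1},\dots,M_n$.
\end{enumerate}
\end{prop}

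\begin{proof}
Finitely many chains are listed, so a single value $q'$ serves for all of them. Let $\rho$ be $q$-separated, with $q$ large in terms of $q'$ and $I$. We may assume that $\rho$ has the form given in Lemma \ref{lem:normal}(a). Put
\[
E=M_h,\qquad d=\dim E,\qquad q_1=q/p^{d-1},\qquad\cO=\ps{k}{\varpi,t},\qquad\mathbb D=\{y\in\Omega:|y|<1\}.
\]
For $y\in\mathbb D$, the symbols $\ord_y$, $\pol_y$ and $u_y$ refer to the field $\ls{\Omega}{t-y}$. We shall deform $g_i$ and $r_i$ to elements $\tilde g_i$ and $\tilde r_i$ of $M_i\otimes\operatorname{Frac}\cO$. For $i<h$ we leave them unchanged.

\emph{Step 1: the factor $M_h$.} Let $Q:E\to K^{q_1}$ correspond to $g_h$ under Lemma \ref{lem:moore}. Define the character $\eta$ of $C$ by $\eta^{p^{d-1}}=\psi$. By the uniqueness in that lemma, the equivariance of $g_ht$ is equivalent to
\begin{equation}\label{eq:equiv}
Q(\gamma e)\circ\gamma=\eta(\gamma)Q(e)\qquad(\gamma\in C,\ e\in E).
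\end{equation}
Choose a basis $e_1,\dots,e_d$ such that each subspace $\{e:\ord Q(e)\ge\nu\}$ is spanned by part of it. Let $\lambda_1,\dots,\lambda_d$ be the dual basis. If $\lambda_s(e)=1$, then $\ord Q(e)\le\ord Q(e_s)$. So (\ref{eq:moore}) gives
\begin{equation}\label{eq:ordQ}
\pol(\lambda_sg_h)\le p^{d-1}\ord Q(e_s),\qquad\text{and hence}\qquad p^{1-d}N_h\le\ord Q(e)\le N_h^+\quad(e\neq0).
\end{equation}

If $h=1$, put $b=0$. If $h>1$, let $b$ be a multiple of $mq$ with
\[
N_h/\sqrt q\le b\le2N_h/\sqrt q.
\]
Such a $b$ exists because $N_h\ge q^2/2$ by (\ref{eq:growth}). In both cases $b<\ord Q(e)$ for all $e\ne0$.

By the assumption on $W$, there is an injective linear map $\ell:W\to k$ with $\ell(\gamma w)=\eta(\gamma)\ell(w)$. Define
\[
\tilde Q(v+w)=Q(v+w)+\varpi^qt^b\ell(w)\qquad(v\in V,\ w\in W).
\]
The map $\tilde Q$ is injective and satisfies (\ref{eq:equiv}), and its values are $q_1$-th powers in $\cO$. For $e\notin V$ we have $\ord_0\tilde Q(e)=b$. For $0\ne e\in V$, the function $\tilde Q(e)=Q(e)$ vanishes only at $0$. Let $\tilde g_h$ be the element attached to $\tilde Q$ by (\ref{eq:moore}). It reduces to $g_h$, and $\tilde g_ht$ is equivariant.

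By (\ref{eq:ordQ}) we have $\pol(\lambda_sr_h)\le\ord Q(e_s)/q_1$. Therefore the element
\[
\sum_se_s\otimes(\lambda_sr_h)\bigl(Q(e_s)/\tilde Q(e_s)\bigr)^{1/q_1}
\]
lies in the $C$-stable module $\sum_{e\ne0}e\otimes\tilde Q(e)^{-1/q_1}\cO$. Let $\tilde r_h$ be its average over $C$. It reduces to $r_h$, and for all $\lambda$ and all $y\in\mathbb D$ we have
\begin{equation}\label{eq:rh}
\pol_y(\lambda\tilde r_h)\le q_1^{-1}\max_{\lambda(e)\ne0}\ord_y\tilde Q(e)\le q_1^{-1}\pol_y(\lambda\tilde g_h).
\end{equation}

\emph{Step 2: the factors $M_i$ with $i>h$.} Put
\[
\theta=\prod_{e\ne0}\frac{Q(e)}{\tilde Q(e)},\qquad D=\sum_{e\ne0}\ord Q(e),\qquad D_y=\sum_{e\ne0}\ord_y\tilde Q(e).
\]
The function $\theta$ is a $C$-invariant $q_1$-th power which reduces to $1$, and $D\le p^dN_h^+$. For $i>h$ define
\[
n_i=\lfloor N_i/2D\rfloor,\qquad\tilde g_i=\theta^{n_i}g_i,\qquad\tilde r_i=r_i.
\]
By (\ref{eq:growth}) we have $n_{h+1}\ge\lfloor q/4p^d\rfloor$ and $n_{i+1}\ge\lfloor q/2\rfloor n_i$. Moreover
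\begin{equation}\label{eq:upper}
\pol_0(\lambda\tilde g_i)\ge\tfrac12\pol(\lambda g_i),\qquad\pol_y(\lambda\tilde g_i)=n_iD_y\quad(y\ne0).
\end{equation}
For every $i$, including $i\le h$, the function $1/\lambda\tilde g_i$ lies in $\cO$ and reduces to $1/\lambda g_i$. The Weierstrass preparation theorem then gives
\begin{equation}\label{eq:sum}
\sum_{y\in\mathbb D}\pol_y(\lambda\tilde g_i)=\pol(\lambda g_i).
\end{equation}

\emph{Step 3: the family.} Let $\Delta$ be the distinguished polynomial of $t\prod_{e\ne0}\tilde Q(e)$, and let $\mathcal U\subset\PP_{\ps{k}{\varpi}}$ be the complement of $\Delta=0$. By Weierstrass division, each element of $\cO[1/\Delta]$ is uniquely the sum of an element of $\cO$ and a function on $\mathcal U$ vanishing at $t=\infty$. We call the latter its polar part. Let $F_i$ be the polar part of $\tilde r_i+\tilde g_it$. It is equivariant and reduces to $f_i$. On $\mathcal U$ we put
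\[
\tilde\rho=T_n(F_1,\dots,F_n),\qquad\tilde\tau_i=T_i'(F_1,\dots,F_{i-1}).
\]
The special fibre of $\tilde\rho$ induces $\rho$ at $t=0$. In particular it is connected.

We claim that for all $i\ge h$, all $\lambda$ and all $y\in\mathbb D$,
\begin{equation}\label{eq:key}
u_y(\tilde\tau_i)+\pol_y(\lambda\tilde r_i)=O(q^{-1/2})\cdot\pol_y(\lambda\tilde g_i).
\end{equation}
Let $i=h$. The second term is bounded by (\ref{eq:rh}). The first vanishes unless $h>1$ and $y=0$. In that case it is at most $N_h/q$, whereas $\pol_0(\lambda\tilde g_h)\ge b\ge N_h/\sqrt q$.

Let $i>h$ and $y=0$. By (\ref{eq:rh}), (\ref{eq:sum}) and (\ref{eq:growth}), we have $\pol_0F_j=O(N_j^+)=O(N_i/q)$ for $j<i$. The claim follows from Lemma \ref{lem:coord}(a) and (\ref{eq:upper}).

Let $i>h$ and $y\ne0$. Then $\tilde r_i$ is regular at $y$. The order $\pol_yF_j$ is $0$ for $j<h$, at most $D_y$ for $j=h$, and at most $n_jD_y$ for $h<j<i$. All of these are $O(n_iD_y/q)$, and we conclude in the same way.

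Now $y\tilde g_i$ is a $q_1$-th power over $\ls{\Omega}{t-y}$, so it has the same Artin--Schreier class as its $q_1$-th root. Over this field we therefore have
\begin{equation}\label{eq:local}
\tilde\rho_i\simeq\tilde\tau_i\cdot[r_{i,y}+\tilde g_i\,(t-y)],\qquad r_{i,y}=\tilde r_i+(y\tilde g_i)^{1/q_1}.
\end{equation}
The estimate (\ref{eq:key}) also holds with $r_{i,y}$ in place of $\tilde r_i$.

\emph{Step 4: the genus is constant.} Let $\xi$ be a nontrivial irreducible representation of $P$. Let $i$ be minimal such that $\xi$ is trivial on $P_i$, so that $M_i$ acts through some $\lambda$. Suppose $i\ge h$. By (\ref{eq:key}), (\ref{eq:local}) and (F2), the Artin conductor of $\xi(\tilde\rho)$ at $y$ is $\dim\xi\cdot\pol_y(\lambda\tilde g_i)$. This remains true when the pole order is $0$, since (\ref{eq:key}) then shows that $\xi(\tilde\rho)$ is unramified at $y$. By (\ref{eq:sum}), these conductors add up to the Artin conductor of $\xi(\rho)$. The same conclusion holds for $i<h$, because $\tilde\rho_i$ is then a constant family.

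The conductor-discriminant formula and the Hurwitz formula now show that the curves $Y_0$ and $Y_\Omega$ of Lemma \ref{lem:genus} have the same Euler characteristic.

\emph{Step 5: the generic fibre lifts.} We examine the local actions of $I$ on $Y_\Omega$. Outside $\mathbb D$ the stabilizers are cyclic of order prime to $p$, so these actions lift. Note also that $C$ acts freely on $\mathbb D\setminus\{0\}$.

Suppose that $y\ne0$, or that $y=0$ and $h=1$. Then $\tilde\tau_h$ is trivial at $y$. Put
\[
E_y=\{e\in E:\tilde Q(e)(y)=0\},
\]
and let $P_y\subset P_{h-1}$ be its preimage. If $y\ne0$ and $E_y=0$, then $\tilde\rho$ is unramified at $y$, so we exclude this case. If $y\neq0$, then $E_y\cap V=0$. Since $V\ne0$ or $C\ne1$, this gives $|P_y|<|I|$. If $y=0$ and $h=1$, then $E_0=V$.

Choose a projection $\pi:E\to E_y$, equivariant if $y=0$. By (\ref{eq:moore}), $\lambda\tilde g_h$ has a pole at $y$ exactly when $\lambda$ is nonzero on $E_y$. Hence $F_h-\pi F_h$ is regular at $y$, by (\ref{eq:rh}). So $\tilde\rho$ is induced at $y$ from a $P_y$-torsor. Consider the chain of $P_y$ with factors $E_y,M_{h+1},\dots,M_n$. For the first factor we use $\pi r_{h,y}$ and $\pi\tilde g_h$, and for the others we use (\ref{eq:local}). By (\ref{eq:key}), the $P_y$-torsor is $q'$-separated. It lifts by hypothesis 1 or 2.

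Finally, suppose that $y=0$ and $h>1$. Write $\tilde g_h=g_V+g_W$ and $\tilde r_h=r_V+r_W$, and consider the chain in hypothesis 3. For the factor $M_h/V\simeq W$ we use $r_W$, $g_W$ and the image of $\tilde\tau_h$. For the factor $V$ we use $r_V$, $g_V$ and $\tau=\tilde\tau_h\cdot[r_W+g_Wt]$. By (\ref{eq:moore}) we have $\pol_0g_W=p^{d-1}b$, so that $u_0(\tau)=O(b)$. On the other hand,
\[
\pol_0g_V\ge p^{1-d}N_h\ge\tfrac12p^{1-d}\,b\sqrt q.
\]
Together with (\ref{eq:key}), this shows that $\tilde\rho$ is $q'$-separated at $0$. It lifts by hypothesis 3.

By the local-global principle, $Y_\Omega$ lifts. By Lemma \ref{lem:genus}, so does $Y_0$, and hence so does $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sep}]
Let $a$ be the largest index for which $I/P_a$ is cyclic. We use induction on the triple $(|I|,\ \log_p|P|-n,\ a)$, ordered lexicographically. If $a=n$, then $I$ is cyclic and all its local actions lift \cite{OW,Pop}. So assume $a<n$. Admissibility passes to subgroups $P'\rtimes C$. Thus hypotheses 1 and 2 of Proposition \ref{prop:split} hold by induction in each of the cases below, and only hypothesis 3 needs to be checked.

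\emph{Case 1: $C=1$ and some $M_h$ has dimension at least $2$.} Take a line $V\subset M_h$ and a complement $W$. The chain in hypothesis 3 is longer than the given one, so it is good by induction.

\emph{Case 2: $C\ne1$ and $a=0$.} Since $I/P_1$ is not cyclic, $M_1$ is a nontrivial module. Hence $M_1\simeq\Fp(\psi)$. Take $h=1$, $V=0$ and $W=M_1$.

\emph{Case 3: all factors are irreducible and $a\ge1$.} The group $A=P/P_{a+1}$ is a central extension of a cyclic group, so it is abelian. Put $W=M_{a+1}$. We claim that $A=Z\times W$, where $Z$ is cyclic and centralized by $C$.

If $C=1$, then $W$ has order $p$ and $A$ is not cyclic. Any lift of a generator of $P/P_a$ then generates a suitable $Z$. If $C\ne1$, take $Z=A^C$. By coprime action, $Z$ is a quotient of the cyclic group $P^C$ and maps onto $P/P_a$. If $W$ were the trivial module, we would have $A=Z$, and $I/P_{a+1}$ would be cyclic. Thus $W\simeq\Fp(\psi)$ and $Z\cap W=0$, as claimed.

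Let $V\subset Z$ be the subgroup of order $p$. Then $P_{a-1}/P_{a+1}=V\oplus W$. By Lemma \ref{lem:normal}(b), it suffices to show that the chain obtained by deleting $P_a$ is good. We apply Proposition \ref{prop:split} to it with $h=a$. If $a>1$, the chain in hypothesis 3 is the original one with the factors $V$ and $W$ interchanged. It has length $n$, and its $a$-th quotient $(Z/V\times W)\rtimes C$ is not cyclic. Its invariant $a$ is therefore smaller, and it is good by induction.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

\subsection{Deforming a cover into a liftable one}
\begin{thm}\label{thm:main}
Let $f:Y\to X$ be a $G$-cover with branch locus $B$, and put $U=X\setminus B$. The following are equivalent.
\begin{enumerate}
\item[\rm(a)] All pairs $(I_y,\chi_y)$ are admissible.
\item[\rm(b)] The restriction of $f$ to $U$ is the special fibre of a $G$-torsor on $U\times\Spec\ps{k}{\varpi}$ whose geometric generic fibre compactifies to a liftable $G$-cover of the same type as $f$.
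\item[\rm(c)] There is a liftable $G$-cover of $X$, defined over $k$, of the same type as $f$.
\end{enumerate}
In {\rm(b)} and {\rm(c)} one can arrange that the conductor at each branch point is at most that of $f$, multiplied by a constant which depends only on the inertia group.
\end{thm}
\begin{proof}
Lemma \ref{lem:closed}(b) shows that (b) implies (c). Proposition \ref{prop:nec} shows that (c) implies (a).

Assume (a). We may suppose $B\ne\emptyset$, since \'etale covers lift. Fix $b\in B$ and a point $y$ above it, with inertia group $I=P\rtimes C$. Choose a chain with irreducible factors, and let $q$ be given by Theorem \ref{thm:sep}. By Lemma \ref{lem:coord}(b), the local action at $y$ corresponds to a torsor $\rho=T_n(f_1,\dots,f_n)$ with $\pol f_i=O(u(\rho))$.

We choose vectors $0\ne\mu_i\in M_i\otimes k$ and positive multiples $N_i$ of $q$ as follows. If $M_i$ is the trivial module, then $\mu_i$ is arbitrary and $N_i\equiv1\pmod m$. Otherwise $M_i\simeq\Fp(\psi)$. In this case $\mu_i$ is an eigenvector of $C$ with character $\psi$, and $N_i\equiv0\pmod m$. In both cases $\mu_it^{1-N_i}$ is equivariant. The linear forms which kill $\mu_i$ make up a proper submodule of the dual of $M_i$, so $\lambda\mu_i\ne0$ for all $\lambda$. Put
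\[
F_i=f_i+\varpi\mu_it^{1-N_i}.
\]
We take $N_1,N_2,\dots$ successively so large that
\[
N_i\ge q\cdot\max\bigl(\pol f_i,\ u(T_i'(F_1,\dots,F_{i-1}))\bigr),
\]
where the conductor is computed over $\ls{\Omega}{t}$. By Lemma \ref{lem:coord}(a), this is possible with $N_i=O(u(\rho))$.

Consider the torsor $T_n(F_1,\dots,F_n)$ over $\ps{k}{t,\varpi}[1/t]$. At $\varpi=0$ it is $\rho$. Over $\ls{\Omega}{t}$ it is $q$-separated, with $r_i=f_i$ and $g_i=\varpi\mu_it^{-N_i}$. It therefore defines a liftable local action of $I$, with tangent character $\chi_y$ and conductor $O(u(\rho))$.

We view this torsor as an $I$-torsor over $\ps{k}{s,\varpi}[1/s]$, where $s=t^m$, and let $T_b$ be the induced $G$-torsor. Lemma \ref{lem:patch} patches the $T_b$ to the restriction of $f$ to $U$. The geometric generic fibre is connected and has the same type as $f$. It lifts by the local-global principle.
\end{proof}

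\begin{remark}
The proof shows in passing that $I$ has a liftable local action with tangent character $\chi$ exactly when $(I,\chi)$ is admissible. So Matignon's question \cite[\S7.3]{Problems} has a positive answer. Admissibility is stronger than the Green--Matignon condition of \cite[\S1]{CGH}. For example, let $p=2$ and $m=7$, and let $P$ be the sum of the two irreducible $\mathbb{F}_2[C]$-modules of dimension $3$. This group satisfies their condition, but it is not admissible for any $\chi$.
\end{remark}

\subsection{Abhyankar's conjecture with good reduction}
We call an \'etale Galois cover of an affine curve liftable if its smooth compactification lifts.

\begin{thm}\label{thm:abh}
{\rm(a)} Every quasi-$p$ group is the group of a liftable \'etale cover of $\Aff_k$.

{\rm(b)} Let $U$ be a connected smooth affine curve and $x\in U(k)$. Every finite quotient of $\pi_1(U)$ is the group of a liftable \'etale cover of $U\setminus\{x\}$.

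{\rm(c)} If $U\not\simeq\Aff_k$, then some finite quotient of $\pi_1(U)$ is not the group of any liftable \'etale cover of $U$.
\end{thm}
In terms of characteristic $0$, part (a) says that every quasi-$p$ group is the group of a cover of the projective line which has good reduction and whose branch points all lie in one residue disc.
\begin{proof}
(a) By Raynaud's theorem \cite{Raynaud}, a quasi-$p$ group $G$ is the group of an \'etale cover of $\Aff_k$. Pull it back along $w\mapsto w^m$, where $m$ is the tame ramification index at $\infty$. The result is connected, because $G$ has no nontrivial quotient of order prime to $p$. Its inertia groups are $p$-groups. Now apply Theorem \ref{thm:main}.

For the other parts, write $U=X\setminus B$, where $X$ has genus $g$ and $|B|=r$. By \cite[XIII, 2.12]{SGA1}, the maximal prime-to-$p$ quotient of $\pi_1(U)$ has generators $a_i,b_i$ ($i\le g$) and $c_j$ ($j\le r$), with the single relation $\prod[a_i,b_i]\prod c_j=1$. The $c_j$ generate inertia groups. In particular this quotient is free as a pro-prime-to-$p$ group.

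(b) Let $G$ be a finite quotient of $\pi_1(U)$, and let $H$ be the subgroup generated by its $p$-subgroups. By the Frattini argument and the Schur--Zassenhaus theorem, $G$ has a subgroup $F$ of order prime to $p$ with $HF=G$. By freeness, the surjection $\pi_1(U)\to G/H$ lifts to a homomorphism $\pi_1(U)\to F$. Let $T$ be the induced $G$-torsor. It is tamely ramified along $B$, and $H$ permutes its components transitively.

By (a), there is a liftable \'etale $H$-cover of the affine $w$-line. Pull it back to $\ps{k}{s,\varpi}[1/s]$ along $w=\varpi/s$, where $s$ is a parameter at $x$. The pullback is trivial at $\varpi=0$. It is connected, since $k(w)$ is algebraically closed in $\ls{k(w)}{s}\supset\ps{k}{s,\varpi}$. Let $T_x$ be the induced $G$-torsor.

Apply Lemma \ref{lem:patch} to $B\cup\{x\}$, with constant torsors at the points of $B$. We obtain a $G$-cover of $X_\Omega$ which is tame over $B$ and has a liftable local action over $x$. It therefore lifts, and Lemma \ref{lem:closed}(b) gives a liftable cover over $k$.

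(c) Let $l\ne p$ be an odd prime. Let $F$ be the largest quotient of $\pi_1(U)$ of exponent dividing $l$ and nilpotency class at most $2$. This group is finite. Since $(g,r)\ne(0,1)$, every $c_j$ has nontrivial image in $F$. All surjections $\pi_1(U)\to F$ have the same kernel, so every $F$-cover of $U$ is ramified at every point of $B$.

By Artin--Schreier theory, $G=F\times(\mathbb{Z}/p)^{g+r+1}$ is a quotient of $\pi_1(U)$. In any $G$-cover of $U$, the inertia groups over $B$ are abelian of order divisible by $l$. If the cover lifts, they are cyclic by Proposition \ref{prop:nec}. Dividing $G$ by $F$ and by these inertia groups then gives an \'etale elementary abelian $p$-cover of $X$ of rank at least $g+1$. This is impossible, because the $p$-rank of $X$ is at most $g$.
\end{proof}

\subsection{Lifting after base change}
\begin{lemma}\label{lem:embed}
Let a finite group $I$ act faithfully on $\ps{k}{z}$ and on $\ps{k}{z'}$. Then there is an injective $I$-equivariant local $k$-homomorphism $\ps{k}{z}\to\ps{k}{z'}$.
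\end{lemma}
\begin{proof}
Put $A'=\ps{k}{z'}$, with maximal ideal $\fm'$, and let $I$ act diagonally on $\ps{A'}{z}$. For $\alpha\in A'$, the series
\[
w=\sum_{\sigma\in I}\sigma(\alpha z)=\beta z+\cdots
\]
is invariant. By the linear independence of automorphisms, we can choose $\alpha$ so that $\beta\ne0$. Choose a nonzero invariant element $\epsilon\in\beta^2\fm'$.

The series $\beta^{-2}w(\beta x)=x+\cdots$ has coefficients in $A'$, so it defines a bijection of $\fm'$. Hence there is a unique continuous $A'$-algebra map $\iota:\ps{A'}{z}\to A'$ with $\iota(w)=\epsilon$ and $\iota(z)\in\beta\fm'$. Each map $\sigma\iota\sigma^{-1}$ has the same two properties, so $\iota$ is equivariant. Since $\iota(z)\ne0$, its restriction to $\ps{k}{z}$ is injective.
\end{proof}

\begin{thm}\label{thm:base}
{\rm(a)} Let $I=P\rtimes C$ act faithfully on $\ps{k}{z}$. The action extends to a liftable action of $I$ on some finite separable extension $\ps{k}{z'}$ if and only if $(I,\chi')$ is admissible for some character $\chi'$ with kernel $P$. In particular, this holds for every action of a $p$-group.

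{\rm(b)} Let $Y\to X$ be any $G$-cover. There is a finite separable map $X'\to X$ such that the normalization $Y'$ of $Y\times_XX'$ is connected, the $G$-cover $Y'\to X'$ lifts, and each point of $Y'$ has the same wild inertia group as its image in $Y$. The full inertia groups can be preserved if and only if they all satisfy the condition in {\rm(a)}.
\end{thm}
\begin{proof}
(a) The condition is necessary by Proposition \ref{prop:nec}. If it holds, the construction in the proof of Theorem \ref{thm:main} gives a liftable action of $I$ on $\ps{k}{z'}$. Embed $\ps{k}{z}$ into this ring by Lemma \ref{lem:embed}. Let $j$ be maximal such that the image lies in $\ps{k}{z'^{p^j}}$. This subring is $I$-stable and separable over $\ps{k}{z}$. Its action is obtained from the one on $\ps{k}{z'}$ by applying an automorphism of $k$ to the coefficients, so it lifts as well.

(b) For each branch point $b$, let $K_b$ be the completion of $k(X)$ at $b$, and let $L_b$ be the completion of $k(Y)$ at a point $y$ above $b$. Let $J_b$ be the wild inertia group at $y$, or the full inertia group if it is to be preserved. By (a), there is a finite separable extension $K_b'$ of $L_b^{J_b}$ such that $L_bK_b'/K_b'$ is a liftable $J_b$-extension.

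Let $\delta$ be a common multiple of the degrees $[K_b':K_b]$, and let $b_0$ be a point of $X$ which is not a branch point. By weak approximation and Krasner's lemma, there is a separable polynomial of degree $\delta$ over $k(X)$ which is irreducible over $K_{b_0}$ and which defines a product of copies of $K_b'$ over each $K_b$. Let $X'\to X$ be the corresponding map of curves.

The field $k(Y)$ embeds in $K_{b_0}$. So the polynomial remains irreducible over $k(Y)$, and $Y'$ is connected. The nontrivial local actions of $Y'\to X'$ are those of the extensions $L_bK_b'/K_b'$, and the cover lifts by the local-global principle. The necessity in the last assertion is again Proposition \ref{prop:nec}.
\end{proof}

\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}\setlength{\parskip}{0pt}
\bibitem{BM} J.~Bertin, A.~M\'ezard, D\'eformations formelles des rev\^etements sauvagement ramifi\'es de courbes alg\'ebriques, \emph{Invent. Math.} 141 (2000).
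\bibitem{Problems} I.~Bouw et al., Problems from the workshop on ``Automorphisms of Curves'' (Leiden, August 2004), arXiv:math/0411059.
\bibitem{Brewis} L.~H.~Brewis, Liftable $D_4$-covers, \emph{Manuscripta Math.} 126 (2008).
\bibitem{CGH} T.~Chinburg, R.~Guralnick, D.~Harbater, The local lifting problem for actions of finite groups on curves, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 44 (2011).
\bibitem{DR} A.~Duncan, Z.~Reichstein, Versality of algebraic group actions and rational points on twisted varieties, \emph{J. Algebraic Geom.} 24 (2015).
\bibitem{FM} J.~Fresnel, M.~Matignon, On M-O.~Ore determinants, arXiv:2201.02361.
\bibitem{Garuti} M.~Garuti, Prolongement de rev\^etements galoisiens en g\'eom\'etrie rigide, \emph{Compositio Math.} 104 (1996).
\bibitem{GM} B.~Green, M.~Matignon, Liftings of Galois covers of smooth curves, \emph{Compositio Math.} 113 (1998).
\bibitem{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.
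\bibitem{Harbater93} D.~Harbater, Formal patching and adding branch points, \emph{Amer. J. Math.} 115 (1993).
\bibitem{Harbater94} D.~Harbater, Abhyankar's conjecture on Galois groups over curves, \emph{Invent. Math.} 117 (1994).
\bibitem{Harbater03} D.~Harbater, Abhyankar's conjecture and embedding problems, \emph{J. Reine Angew. Math.} 559 (2003).
\bibitem{Hayashi} T.~Hayashi, The strong Oort conjecture in odd characteristic, arXiv:2612.26207.
\bibitem{KR} J.~Kalita, A.~Ray, The refined local lifting conjecture for metacyclic groups, arXiv:2611.29297.
\bibitem{Matignon} M.~Matignon, $p$-groupes ab\'eliens de type $(p,\dots,p)$ et disques ouverts $p$-adiques, \emph{Manuscripta Math.} 99 (1999).
\bibitem{MPT} M.~Matignon, G.~Pagot, D.~Turchetti, On the arithmetic and geometry of spaces $L_{m+1,n}$, arXiv:2503.19533.
\bibitem{A4} A.~Obus, The local lifting problem for $A_4$, \emph{Algebra Number Theory} 10 (2016).
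\bibitem{Survey} A.~Obus, Lifting of curves with automorphisms, arXiv:1703.01191.
\bibitem{OW} A.~Obus, S.~Wewers, Cyclic extensions and the local lifting problem, \emph{Ann. of Math.} 180 (2014).
\bibitem{Pagot} G.~Pagot, $\Fp$-espaces vectoriels de formes diff\'erentielles logarithmiques sur la droite projective, \emph{J. Number Theory} 97 (2002).
\bibitem{Pop} F.~Pop, The Oort conjecture on lifting covers of curves, \emph{Ann. of Math.} 180 (2014).
\bibitem{Raynaud} M.~Raynaud, Rev\^etements de la droite affine en caract\'eristique $p>0$ et conjecture d'Abhyankar, \emph{Invent. Math.} 116 (1994).
\bibitem{RV} Z.~Reichstein, A.~Vistoli, Essential dimension of finite groups in prime characteristic, \emph{C. R. Math. Acad. Sci. Paris} 356 (2018).
\bibitem{Saltman} D.~Saltman, Generic Galois extensions and problems in field theory, \emph{Adv. Math.} 43 (1982).
\bibitem{Weaver} B.~Weaver, The local lifting problem for $D_4$, \emph{Israel J. Math.} 228 (2018).
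\end{thebibliography}

\end{document}
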